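\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ex}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title[Proximity Bounds from Few Columns]{Proximity Bounds from Few Columns in Integer Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the integer linear program
$\max\{c\cdot x: Ax=b,\ 0\le x\le u,\ x\in\Z^n\}$,
where $A$ is an integer $m\times n$ matrix of rank $m<n$ and the entries of $u$ may be infinite. In the absence of upper bounds, Aliev, Averkov, Jones and Oertel showed that every optimal vertex of the LP relaxation is within Euclidean distance $\sqrt{\det(AA^\top)}-1$ of an optimal integer solution. We prove that, for every $u$, the matrix $A$ in this estimate can be replaced by a submatrix whose number of columns is bounded by a polynomial in $m$ alone. The main step is the $\ell_\infty$-proximity bound $O(m^3\log^2(2m))\,\Delta_m$, where $\Delta_m$ is the largest absolute $m\times m$ minor of $A$. Earlier bounds in terms of $m$ and $\Delta_m$ were either superlinear in $\Delta_m$ or at least exponential in $m$. The same estimate holds for Graver basis elements.
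\end{abstract}

\maketitle

\section{Introduction and main results}

Let $A\in\Z^{m\times n}$ have rank $m<n$, let $b\in\Z^m$, and let $u\in(\Z_{\ge0}\cup\{\infty\})^n$. These data determine a polyhedron and its integer hull,
\[
P=\{x\in\R^n: Ax=b,\ 0\le x\le u\},\qquad P_I=\conv(P\cap\Z^n).
\]
For $c\in\Q^n$ we study the integer program
\begin{equation}\label{IP}
\max\{c\cdot x: x\in P\cap\Z^n\},
\end{equation}
always assumed to have an optimal solution, together with its relaxation
\begin{equation}\label{LP}
\max\{c\cdot x: x\in P\}.
\end{equation}
The program is in \emph{standard form} if all entries of $u$ are infinite. Given an optimal vertex $x^*$ of \eqref{LP}, the proximity problem asks how close to $x^*$ one can find an optimal solution $z^*$ of \eqref{IP}.

We write $a_1,\dots,a_n$ for the columns of $A$. For $\tau\subset[n]$, the symbols $A_\tau$ and $x_\tau$ stand for the submatrix and the subvector indexed by $\tau$. The largest absolute value of a $k\times k$ minor of $A$ is $\Delta_k=\Delta_k(A)$, the greatest common divisor of the $m\times m$ minors is $\gcd(A)$, and
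\[
\Delta(A)=\sqrt{\det(AA^\top)}=\Bigl(\sum_{|\gamma|=m}(\det A_\gamma)^2\Bigr)^{1/2}.
\]
Logarithms without a base are natural, and $C,C_1,C_2$ are absolute constants.

The classical estimate $\|x^*-z^*\|_\infty\le(n-m)\Delta_m$ comes from Cook et al.\ \cite{CGST}, and Celaya et al.\ \cite{CKPW} lowered it by a constant factor. Eisenbrand and Weismantel \cite{EW} removed the dependence on $n$. Their argument gives (see \cite{LPSX1})
\begin{equation}\label{eq:EW}
\|x^*-z^*\|_1\le\min\{m(2m\Delta_1+1)^m,\ m(2m+1)^m\Delta_m\}.
\end{equation}
Polynomial dependence on $m$ has so far come at the price of superlinear growth in $\Delta_m$. For the standard form, Lee, Paat, Stallknecht and Xu \cite{LPSX1} used sparsity of optimal solutions to prove
\begin{equation}\label{eq:LPSX1}
\|x^*-z^*\|_1<3m^2\log_2\bigl(2\sqrt m\,\Delta_m^{1/m}\bigr)\,\Delta_m .
\end{equation}
Sparsity is not available for general $u$. In that setting the same authors \cite{LPSX2} bound the $\ell_1$-distance from $x^*$ to $P\cap\Z^n$ by
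\begin{equation}\label{eq:LPSX2}
m(m+1)^2\Delta_m^3+(m+1)\Delta_m,
\end{equation}
and their method yields $O(m^5\Delta_m^2)$ when combined with the column bound of Averkov and Schymura \cite{AS}.

Two recent papers obtain tight results in standard form. Aliev, Averkov, Jones and Oertel \cite[Theorems 1 and 2]{AAJO}, extending a feasibility result of Aliev, Celaya and Henk \cite{ACH}, proved the asymptotically tight bound
\begin{equation}\label{eq:AAJO}
\|x^*-z^*\|_2\le\frac{\Delta(A)}{\gcd(A)}-1 .
\end{equation}
Kuhlmann and Xu \cite{KX} found the sharp bounds for all norms when $m=1$, and the sharp $\ell_\infty$-bound $\Delta_m-1$ when $m=2$.

Our first result is a bound that is both linear in the minors and polynomial in $m$. For $\tau=\{i_0<\dots<i_m\}\subset[n]$, Cramer's rule provides the kernel vector
\[
g_\tau=\sum_{j=0}^m(-1)^j\det(A_{\tau\setminus\{i_j\}})\,e_{i_j}.
\]
We put
\[
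\CC(A)=\frac1{\gcd(A)}\conv\{\pm g_\tau:\ |\tau|=m+1\}.
\]

\begin{thm}\label{thm:poly}
There is a function $\kappa(m)=O(m^3\log^2(2m))$ with the following property. For every optimal vertex $x^*$ of \eqref{LP}, some vertex $z^*$ of $P_I$ is optimal for \eqref{IP} and satisfies
\[
x^*-z^*\in\kappa(m)\,\CC(A).
\]
\end{thm}

Each $g_\tau$ has at most $m+1$ nonzero entries, all bounded by $\Delta_m$, and Hadamard's inequality gives $\Delta_m\le m^{m/2}\Delta_1^m$. This proves the following corollary.

\begin{cor}\label{cor:p}
In the setting of Theorem \ref{thm:poly}, for all $1\le p\le\infty$,
\begin{equation}\label{eq:p}
\|x^*-z^*\|_p\le\kappa(m)(m+1)^{1/p}\frac{\Delta_m}{\gcd(A)}
\le\kappa(m)(m+1)^{1/p}(\sqrt m\,\Delta_1)^m .
\end{equation}
\end{cor}

The $\ell_\infty$-distance can be as large as $\Delta_m-1$ for every $m$ (see \cite{AHO,KX}). Hence \eqref{eq:p} determines the worst-case proximity up to a factor that is polynomial in $m$ and independent of $\Delta_m$. For $p=1$ it replaces the factor $m(2m+1)^m$ in \eqref{eq:EW} by $O(m^4\log^2(2m))$. It is smaller than \eqref{eq:LPSX2} once $\Delta_m\ge C\sqrt m\log(2m)$. It also removes the factor $\log\Delta_m$ from \eqref{eq:LPSX1}, although for standard form programs \eqref{eq:LPSX1} remains the smaller bound until $\log\Delta_m$ reaches the order $m^3\log^2(2m)$.

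With the help of Theorem \ref{thm:poly} we then strengthen \eqref{eq:AAJO} without losing any constant factor.

\begin{thm}\label{thm:local}
There is a function $N(m)=O(m^{10}\log^4(2m))$ with the following property. For every optimal vertex $x^*$ of \eqref{LP}, there are a vertex $z^*$ of $P_I$ that is optimal for \eqref{IP} and a set $\tau\subset[n]$ with $|\tau|\le N(m)$ such that
\begin{equation}\label{eq:local}
\|x^*-z^*\|_2\le\frac{\Delta(A_\tau)}{\gcd(A)}-1 .
\end{equation}
\end{thm}

The same point $z^*$ serves in both theorems. Since $\Delta(A_\tau)\le\Delta(A)$, the bound \eqref{eq:local} implies \eqref{eq:AAJO}, extends it to arbitrary $u$, and inherits its asymptotic tightness. It is strictly smaller whenever $A$ has more than $N(m)$ nonzero columns. The gain is unbounded for each fixed $m$: repeating all columns $t$ times multiplies $\Delta(A)$ by $t^{m/2}$, whereas $\Delta(A_\tau)\le N(m)^{m/2}\Delta_m$. For $m=1$ and the standard form, a bound involving only two columns is due to Kuhlmann and Xu \cite{KX}. For general $m$ in standard form, \eqref{eq:AAJO} and the sparsity bound of \cite{LPSX1} give \eqref{eq:local} with $|\tau|=O(m\log(2m)+\log\Delta_m)$, which is not bounded in terms of $m$.

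Finally, we consider Graver bases. A nonzero vector of the lattice $\Lambda(A)=\ker(A)\cap\Z^n$ belongs to the \emph{Graver basis} of $A$ if it is not a sum of two nonzero vectors of $\Lambda(A)$ from a common closed orthant.

\begin{cor}\label{cor:graver}
The Graver basis of $A$ is contained in $(\kappa(m)+1)\,\CC(A)$. In particular, its elements have $\ell_1$-norm $O(m^4\log^2(2m))\,\Delta_m$.
\end{cor}

Earlier bounds for this norm include $m^{O(m)}\Delta_m$ \cite{DGS} and $O(m^3\Delta_m^3)$ \cite{LPSX2}; see \cite{KOW} for recent work on the related Davenport constants. A conjecture of Henk, Kuhlmann and Weismantel \cite{HKW}, in the form discussed in \cite{KX}, predicts containment in $\CC(A)$ itself. Sissokho \cite{Sis} proved this for $m=1$. Corollary \ref{cor:graver} confirms it up to a polynomial factor in $m$. The conjecture itself remains open, and we do not expect the exponents in $\kappa(m)$ and $N(m)$ to be optimal.

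\section{Reduced vectors and rounding}

Call $r\in\ker(A)$ \emph{reduced} if the only $h\in\Lambda(A)$ with
\begin{equation}\label{eq:box}
h_ir_i\ge0\quad\text{and}\quad|h_i|\le\lceil|r_i|\rceil\qquad(i\in[n])
\end{equation}
is $h=0$. Optimality enters our proofs only through the following version of the exchange argument of \cite{CGST}.

\begin{lemma}\label{lem:reduced}
For every optimal vertex $x^*$ of \eqref{LP}, there is a vertex $z^*$ of $P_I$, optimal for \eqref{IP}, such that $r=x^*-z^*$ is reduced and has at most $m$ noninteger entries.
\end{lemma}

\begin{proof}
Choose $c'$ so that $x^*$ is the unique maximiser of $c'\cdot x$ over $P$. Let $z^*$ be a vertex of the $c$-optimal face of $P_I$ that maximises $c'\cdot x$ on this face. Suppose that a nonzero $h\in\Lambda(A)$ satisfies \eqref{eq:box}. The bounds on the variables are integral, so $z^*+h\in P$. For small $t>0$, each coordinate of $x^*-th$ lies between those of $x^*$ and $z^*$, so $x^*-th\in P$. The latter inclusion gives $c\cdot h\ge0$ and $c'\cdot h>0$, and the point $z^*+h$ contradicts the choice of $z^*$. Finally, at least $n-m$ coordinates of the vertex $x^*$ are at one of their bounds.
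\end{proof}

When estimating $r$ we may assume that
\begin{equation}\label{eq:normal}
r\ge0\qquad\text{and}\qquad\gcd(A)=1 .
\end{equation}
The first condition is achieved by changing signs of columns. For the second, multiply $A$ from the left by the inverse of a basis matrix of $A\Z^n$. This preserves the kernel and divides all absolute $m\times m$ minors by $\gcd(A)$.

We use the Steinitz lemma with the constant of Grinberg and Sevast'yanov.

\begin{lemma}[\cite{GS}]\label{lem:steinitz}
Finitely many vectors of norm at most $1$ with sum zero in a $k$-dimensional normed space can be ordered so that all partial sums have norm at most $k$.
\end{lemma}

For a finite family $(a_i)_{i\in U}$ in $\R^k$, with repetitions allowed, put
\begin{gather*}
\sigma(U)=\sum_{i\in U}a_i,\qquad\Sigma(U)=\{\sigma(V):V\subset U\},\\
Z^+(U)=\sum_{i\in U}[0,a_i],\qquad Q(U)=\conv\{\pm a_i:i\in U\}.
\end{gather*}
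We identify a family with its index set, and call it \emph{zero-sum free} if $\sigma(V)\ne0$ for all nonempty $V\subset U$.

\begin{lemma}\label{lem:round}
Let $v\in Z^+(U)$.
\begin{enumerate}[(i)]
\item There is $s\in\Sigma(U)$ with $v-s\in kQ(U)$.
\item If all minors, of all orders, of the matrix $(a_i)_{i\in U}$ have absolute value at most $1$, then there is $s\in\Sigma(U)$ with $\|v-s\|_\infty\le C_1\log(2k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vertex of $\{y\in[0,1]^U:\sum y_ia_i=v\}$ has at most $k$ fractional entries. Rounding them arbitrarily proves (i).

For (ii), let $M$ be the matrix of the at most $k$ columns with fractional coefficients. Jiang and Reis \cite{JR} proved that the hereditary discrepancy of a real $k\times l$ matrix is at most $C\sqrt{\log(2k)\log(2l)}$ times the maximum of $|\det M'|^{1/j}$ over all $j$ and all $j\times j$ submatrices $M'$. Thus $\operatorname{herdisc}(M)=O(\log(2k))$. By Lov\'asz, Spencer and Vesztergombi \cite{LSV}, every $y\in[0,1]^l$ has a rounding $y'\in\{0,1\}^l$ with $\|M(y-y')\|_\infty\le\operatorname{herdisc}(M)$.
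\end{proof}

\section{Subset sums and zero sums}

In this section $(a_i)_{i\in S}$ is a finite family in $\Z^k$ that spans $\R^k$, where $k\ge1$. Write $Q=Q(S)$ and $Z=\sum_{i\in S}[-a_i,a_i]$, and let $\delta$ be the largest absolute determinant of $k$ members of $S$. We call $S$ \emph{$K$-robust} if
\begin{itemize}
\item[(R1)] $\sigma(S)\in kQ$;
\item[(R2)] $KQ\subset Z$;
\item[(R3)] $|S|\ge K\delta$;
\item[(R4)] whenever a proper subgroup $H$ of $\Z^k$ contains $k$ linearly independent members of $S$, at least $K[\Z^k:H]/2$ members of $S$ lie outside $H$.
\end{itemize}

\begin{prop}\label{prop:zero}
There is an absolute constant $C_2$ such that no $K$-robust family with $K\ge C_2k^2\log^2(2k)$ is zero-sum free.
\end{prop}

The plan is to find sets of subset sums that are almost invariant under translation by the $a_i$, and to use them to cancel a rounding error exactly. For a finite nonempty $X\subset\Z^k$ and $v\in\Z^k$, let
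\[
f_X(v)=\frac{|(X+v)\setminus X|}{|X|}.
\]
The use of this quantity for subset sums goes back to Erd\H os and Heilbronn \cite{EH}. It equals $|(X+v)\triangle X|/(2|X|)$, so it is even and subadditive. It is positive for $v\ne0$.

\begin{lemma}\label{lem:periods}
Let $S$ be zero-sum free and $K$-robust, where $K\ge Ck^2$ and $C$ is sufficiently large. Put $L=\log2+k\log(12000k^2)$. Then there are pairwise disjoint sets $U_1,\dots,U_{2k+2},U',U''\subset S$ with $U'\ne\emptyset$ such that
\begin{equation}\label{eq:reach}
-\Sigma(U_1\cup\dots\cup U_{2k+2}\cup U')\subset Z^+(U''),
\end{equation}
and such that, with $X_\nu=\Sigma(U_\nu)$, the function
\begin{equation}\label{eq:omega}
\omega=\frac1{k^2}\sum_{\nu=1}^{2k}f_{X_\nu}+f_{X_{2k+1}}+f_{X_{2k+2}}
\end{equation}
satisfies $\sum_{i\in S}\omega(a_i)\le800L$.
\end{lemma}

\begin{proof}
\emph{Step 1: a random partition.}
Let $T=300k$, and let $\xi_i$, $i\in S$, be independent and uniform in $[0,1)$. The sets $\{i:(j-1)/T\le\xi_i<j/T\}$, $j\in[T]$, are called \emph{cells}. Let $\mathcal G$ be the event that every cell $V$ satisfies
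\begin{equation}\label{eq:cell}
|V|\ge\delta\qquad\text{and}\qquad\frac1{4T}Z\subset Z^+(V)\subset\frac1TZ .
\end{equation}
We claim that $\mathcal G$ has probability at least $1/2$.

The support function of $Z$ is the norm $\|w\|=\sum_{i\in S}|w\cdot a_i|$, and that of $Z^+(V)$ is $h_V(w)=\sum_{i\in V}\max(w\cdot a_i,0)$. Let $\|w\|=1$. By (R2) we have $|w\cdot a_i|\le1/K$, and then (R1) gives
\[
h_S(w)=\tfrac12(1+w\cdot\sigma(S))\in[0.45,0.55].
\]
By Chernoff's inequality, $h_V(w)\in[0.4/T,0.6/T]$ except with probability at most $2e^{-c_0K/T}$, where $c_0>0$ is absolute. Similarly, by (R3), $|V|\ge\delta$ except with probability at most $e^{-c_0K/T}$. The unit sphere of $\|\cdot\|$ has a $1/6$-net with at most $13^k$ points. These estimates therefore hold for all cells and all points of the net with probability at least
\[
1-T(2\cdot13^k+1)e^{-c_0K/T}\ge1/2 .
\]
In that case, by sublinearity, the maximum $\mu$ of $h_V$ on the sphere satisfies $\mu\le0.6/T+\mu/6$. Thus $\mu\le0.72/T$, and the minimum is at least $0.4/T-\mu/6\ge0.28/T$. This gives \eqref{eq:cell}.

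\emph{Step 2: counting subset sums.}
Put $\theta=e^{-L}\vol_k(Z)$, so that $2\theta=\vol_k(Z)/(40kT)^k$. We show that
\begin{align}
|\Sigma(U)|&\le\vol_k(Z)&&\text{for every }U\subset S,\label{eq:upper}\\
|\Sigma(U)|&\ge2\theta&&\text{if $\mathcal G$ holds and $U$ contains six cells.}\label{eq:lower}
\end{align}
Let $B_0$ be a matrix of $k$ members of $S$ with $|\det B_0|=\delta$. The sets $s-B_0[0,1)^k$, $s\in\Sigma(U)$, lie in $Z$ and have volume $\delta$, and no point belongs to more than $\delta$ of them. This proves \eqref{eq:upper}.

For \eqref{eq:lower} we measure distances in the norm $\|B_0^{-1}v\|_\infty$. By Cramer's rule, its unit ball contains $Q$. Let $V_1,\dots,V_6\subset U$ be cells. By \eqref{eq:cell}, $-\sigma(V_2)\in Z^+(V_3\cup\dots\cup V_6)$. Hence Lemma \ref{lem:round}(i) provides a set $W$ with $V_2\subset W\subset V_2\cup\dots\cup V_6$ and $\sigma(W)\in kQ$. As in \cite{EW}, append $k$ copies of $-\sigma(W)/k$ to $W$, apply Lemma \ref{lem:steinitz}, and delete the copies again. This orders $W$ so that all partial sums have norm at most $2k$. They are distinct because $S$ is zero-sum free, so they form a set $Y\subset\Sigma(W)$ with $|Y|\ge\delta$ and diameter at most $4k$.

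Let $Y'$ be a maximal subset of $\Sigma(V_1)$ with pairwise distances greater than $4k$. By Lemma \ref{lem:round}(i), the balls of radius $5k$ around the points of $Y'$ cover $Z^+(V_1)$. Therefore $|Y'|(10k)^k\delta\ge\vol_k(Z)/(4T)^k$. It follows that
\[
|\Sigma(U)|\ge|Y+Y'|=|Y|\,|Y'|\ge2\theta .
\]

\emph{Step 3: slow growth.}
Let $\phi(U)=\log\max(|\Sigma(U)|,\theta)$ and
\[
\partial_i\phi(U)=\phi(U\cup\{i\})-\phi(U\setminus\{i\})\ge0 .
\]
By \eqref{eq:upper}, the values of $\phi$ lie in an interval of length $L$. We claim that
\begin{equation}\label{eq:influence}
f_{\Sigma(U)}(a_i)\le2\,\partial_i\phi(U)\quad\text{for all }i\in S,\text{ if }|\Sigma(U)|\ge2\theta .
\end{equation}
Indeed, put $X^-=\Sigma(U\setminus\{i\})$ and $X^+=\Sigma(U\cup\{i\})=X^-\cup(X^-+a_i)$. Then $\theta\le|X^-|\le|X^+|\le2|X^-|$. The set $(X^-+a_i)\setminus X^-$ has $|X^+|-|X^-|$ elements, and its translate by $a_i$ contains $(X^++a_i)\setminus X^+$. Since $\Sigma(U)$ is one of $X^\pm$, we get $f_{\Sigma(U)}(a_i)\le|X^+|/|X^-|-1$. Now \eqref{eq:influence} follows from $t-1\le2\log t$ for $t\in[1,2]$.

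Let $S_t=\{i:\xi_i<t\}$ and $\Phi(t)=\Ex\,\phi(S_t)$. Differentiating this polynomial gives the Margulis--Russo formula $\Phi'(t)=\Ex\sum_{i\in S}\partial_i\phi(S_t)$. By the mean value theorem, for each $p\in(0,1]$ there is $t(p)\in[p/2,p]$ with $\Phi'(t(p))\le2L/p$.

Divide $[0,48k/T)$ into consecutive intervals $[s_\nu,s_\nu+p_\nu)$, $\nu\in[2k+2]$, where $p_\nu=12/T=1/(25k)$ for $\nu\le2k$ and $p_{2k+1}=p_{2k+2}=12k/T=1/25$. Put
\[
U_\nu=\{i:s_\nu\le\xi_i<s_\nu+t(p_\nu)\}.
\]
This set contains six cells and has the same distribution as $S_{t(p_\nu)}$. By \eqref{eq:lower} and \eqref{eq:influence},
\[
\Ex\Bigl[\mathbf 1_{\mathcal G}\sum_{i\in S}f_{X_\nu}(a_i)\Bigr]\le\frac{4L}{p_\nu},
\qquad\text{and so}\qquad
\Ex\Bigl[\mathbf 1_{\mathcal G}\sum_{i\in S}\omega(a_i)\Bigr]\le400L .
\]
Thus some outcome in $\mathcal G$ has $\sum_i\omega(a_i)\le800L$. Fix it. Let $U'$ be the cell with number $48k+1$, and let $U''$ be the union of the last $251k$ cells. By \eqref{eq:cell}, $U'$ is nonempty, the left side of \eqref{eq:reach} lies in $(49k/T)Z$, and the right side contains the larger set $(251k/(4T))Z$.
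\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Suppose that $S$ is $K$-robust and zero-sum free, and apply Lemma \ref{lem:periods}. The function $\omega$ is even and subadditive, and $\omega(a_i)>0$ since $a_i\ne0$. Put $\eta=K^{-1}\sum_{i\in S}\omega(a_i)\le800L/K$. As $L=O(k\log(2k))$, a sufficiently large $C_2$ ensures that $K\ge4$ and
\begin{equation}\label{eq:eta}
(C_1\log(2k)+9)\,k\eta\le1/4 .
\end{equation}

\emph{Step 1: a basis adapted to $\omega$.}
Choose a matrix $B=(b_1,\dots,b_k)$ of members of $S$ that maximises $|\det B|/\prod_j\omega(b_j)$. Let
\[
M=\diag(\omega(b_1),\dots,\omega(b_k))B^{-1},\qquad\|v\|_M=\|Mv\|_\infty .
\]
The matrix with columns $Ma_i/\omega(a_i)$ contains the identity matrix, and its $k\times k$ minors are at most $1$ in absolute value. Hence the same is true of its minors of all orders. By (R2), each $a_l/\eta$ lies in
\[
\frac1{K\eta}Z\subset\conv\{\pm a_i/\omega(a_i):i\in S\}.
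\]
By multilinearity, all minors of the matrix $(Ma_l/\eta)_{l\in S}$ are therefore also at most $1$ in absolute value. The $1\times1$ minors of these two matrices give
\begin{equation}\label{eq:small}
\|a_i\|_M\le\omega(a_i),\qquad\omega(b_j)=\|b_j\|_M\le\eta .
\end{equation}
Moreover, for $z\in\Z^k$, subadditivity gives
\begin{equation}\label{eq:sub}
\omega(Bz)\le\sum_j|z_j|\,\omega(b_j)\le k\|Bz\|_M .
\end{equation}

\emph{Step 2: representing residue classes.}
Let $G=\Z^k/B\Z^k$. We construct $R\subset S$ such that $\Sigma(R)$ maps onto $G$ and
\begin{equation}\label{eq:R}
\sum_{i\in R}\omega(a_i)\le4\eta .
\end{equation}
This is a weighted form of the stabiliser argument familiar from Kneser's addition theorem. Start with $R=\emptyset$. Suppose that the image $Y$ of $\Sigma(R)$ is not all of $G$. Then $H=\{g\in G:Y+g=Y\}$ has index $q\ge2$.

Fewer than $q$ members of $R$ have their class outside $H$. To see this, build the image of $\Sigma(R)$ in $G/H$ by adding the members of $R$ one at a time. If a member $a_i$ does not enlarge the current image, then this image, and hence the final one, is invariant under $a_i$. This forces the class of $a_i$ into $H$.

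By (R4), at least $(K/2-1)q\ge Kq/4$ members of $S\setminus R$ have their class outside $H$. One of them has $\omega(a_i)\le4\eta/q$. Adding it to $R$ enlarges $Y$ by at least one coset of $H$, that is, by at least $|G|/q$ elements. We repeat this until $Y=G$. The numbers $1/q$ from all steps sum to at most $1$, which proves \eqref{eq:R}.

The set $D=\Z^k\cap B[0,1)^k$ is a system of representatives for $G$, and $\|d\|_M\le\eta$ for $d\in D$. Write $d\in D$ as $\sigma(R')+Bz$ with $R'\subset R$ and $z\in\Z^k$. By \eqref{eq:small} and \eqref{eq:R}, $\|Bz\|_M\le5\eta$. Hence \eqref{eq:sub} and \eqref{eq:eta} give
\[
\omega(d)\le4\eta+5k\eta\le1/4\qquad(d\in D).
\]
The set $R$ is needed only for this estimate. Since $f_{X_{2k+1}}\le\omega$ and $f_{X_{2k+2}}\le\omega$, averaging yields points $x\in X_{2k+1}$ and $x'\in X_{2k+2}$ such that each of the sets
\[
D_1=\{d\in D:x+d\in X_{2k+1}\},\qquad D_2=\{d\in D:x'+d\in X_{2k+2}\}
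\]
has more than $|G|/2$ elements. By the pigeonhole principle, $D_1+D_2$ maps onto $G$.

\emph{Step 3: arithmetic progressions.}
By \eqref{eq:omega}, for each $j\in[k]$ at least $k$ indices $\nu\le2k$ satisfy $f_{X_\nu}(b_j)\le k\omega(b_j)$. We may thus choose distinct such indices $\nu(1),\dots,\nu(k)$. A finite set $X$ splits into $f_X(b_j)|X|$ maximal arithmetic progressions with difference $b_j$. Hence $X_{\nu(j)}$ contains such a progression with at least $1/(k\omega(b_j))\ge4$ terms. A middle term $x_j$ of it satisfies
\begin{equation}\label{eq:AP}
x_j+tb_j\in X_{\nu(j)}\quad\text{for all }t\in\Z\text{ with }|t|\,\omega(b_j)\le\frac1{4k}.
\end{equation}

\emph{Step 4: the zero sum.}
Let $v=x_1+\dots+x_k+x+x'+\sigma(U')$. By \eqref{eq:reach}, $-v\in Z^+(U'')$. Lemma \ref{lem:round}(ii), applied to the family $(Ma_i/\eta)_{i\in U''}$, gives $s\in\Sigma(U'')$ with $\|v+s\|_M\le C_1\eta\log(2k)$. By Step 2, there are $d_1\in D_1$, $d_2\in D_2$ and $z\in\Z^k$ with $v+s+d_1+d_2=-Bz$. By \eqref{eq:eta},
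\[
\max_j|z_j|\,\omega(b_j)=\|Bz\|_M\le(C_1\log(2k)+2)\eta\le\frac1{4k}.
\]
In view of \eqref{eq:AP}, the terms of the identity
\[
\sum_{j=1}^k(x_j+z_jb_j)+(x+d_1)+(x'+d_2)+\sigma(U')+s=0
\]
are sums over pairwise disjoint subsets of $S$. Since $U'\ne\emptyset$, the family $S$ is not zero-sum free, a contradiction.
\end{proof}

\section{Volumes and shifted cubes}

Let $\square^l=(-1/2,1/2)^l$. Vaaler \cite{Vaaler} proved that every section of $\square^l$ by a linear subspace has volume at least $1$. Lower bounds for noncentral sections, with smaller constants, were obtained by K\"onig and Rudelson \cite{KR}. For Theorem \ref{thm:local} we need to keep the constant $1$ under small shifts, and we adapt Vaaler's Gaussian comparison to this end. A point has $0$-dimensional volume $1$.

\begin{lemma}\label{lem:cube}
Let $E\subset\R^l$ be a linear subspace of dimension $d$, and let $y\in\R^l$ satisfy $\|y\|_1\le1/6$. Then
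\begin{enumerate}[(i)]
\item $\vol_d(E\cap(y+\square^l))\ge1$;
\item $\vol_d\{x\in E\cap(y+\square^l):v\cdot x>0\}\ge1/2-\|y\|_1$ for every nonzero $v\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The case $d=0$ is clear. For $d\ge1$, the Brunn--Minkowski inequality shows that the $d$th root of the volume is concave in $y$ on the ball $\|y\|_1\le1/6$. It thus suffices to treat the vertices of this ball, and by symmetry we may take $y=e_1/6$. If $E\subset e_1^\perp$, Vaaler's theorem applies. Otherwise, let $\beta\in(0,1]$ be the length of the orthogonal projection of $e_1$ onto $E$, and put $\lambda=\beta^{-2}-1$. With $\Pi_s=(-s,s)\times\square^{l-1}$, central symmetry gives
\begin{equation}\label{eq:split}
\vol_d(E\cap(y+\square^l))=\tfrac12\vol_d(E\cap\Pi_{1/3})+\tfrac12\vol_d(E\cap\Pi_{2/3}).
\end{equation}

We use the following theorem of Kanter \cite{Kanter}. Let $\mu_i,\nu_i$, $i\in[l]$, be probability measures on $\R$ with even log-concave densities and $\mu_i([-t,t])\ge\nu_i([-t,t])$ for all $t>0$. Then $\bigotimes\mu_i\ge\bigotimes\nu_i$ on all closed origin-symmetric convex sets.

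Take $\mu_1=\nu_1$ uniform on $(-s,s)$. For $i\ge2$, take $\mu_i$ uniform on $(-1/2,1/2)$ and $\nu_i$ with density $e^{-\pi t^2}$. Applying the theorem to the closed $\epsilon$-neighbourhood of $E$ and letting $\epsilon\to0$, we obtain
\[
\vol_d(E\cap\Pi_s)\ge\int_{x\in E,\ |x_1|<s}e^{-\pi(\|x\|_2^2-x_1^2)}\,dx
=\sqrt{1+\lambda}\int_{-s}^se^{-\pi\lambda t^2}\,dt .
\]
So \eqref{eq:split} is at least $\sqrt{1+\lambda}\;\Ex\,e^{-\pi\lambda\xi^2}$, where $\xi$ is uniform on $(-1/3,2/3)$. If $\zeta$ has density $e^{-\pi t^2}$, then $\sqrt{1+\lambda}\;\Ex\,e^{-\pi\lambda\zeta^2}=1$. It remains to check that
\[
\Pr(|\zeta|\le t)\le\Pr(|\xi|\le t)=\min(2t,\ t+1/3,\ 1)\qquad(t\ge0).
\]
The bounds $2t$ and $1$ are clear. The difference $\Pr(|\zeta|\le t)-t=\int_0^t(2e^{-\pi s^2}-1)\,ds$ is largest at $t_0=\sqrt{(\log2)/\pi}$. Since $e^{-a}\le1-a+a^2/2$ for $a\ge0$, its value there is at most $t_0(1-\frac23\log2+\frac15\log^22)<0.3$.

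(ii) Let $D=\diag(1-2|y_1|,\dots,1-2|y_l|)$. The set $E\cap(y+\square^l)$ contains the origin-symmetric set $D(D^{-1}E\cap\square^l)$. The diagonal entries of $D$ lie in $(0,1]$, so $D$ multiplies $d$-dimensional volumes by at least $\det D\ge1-2\|y\|_1$. Now apply Vaaler's theorem to $D^{-1}E$.
\end{proof}

\section{Proof of Theorem \ref{thm:poly}}

Put $K=C_2m^2\log^2(2m)$ and $\kappa(m)=2mK$. By Lemma \ref{lem:reduced}, the theorem follows from the next statement.

\begin{prop}\label{prop:reduced}
Every reduced vector $r$ lies in $\kappa(m)\,\CC(A)$.
\end{prop}

\begin{proof}
Assume \eqref{eq:normal}. If the claim fails, then by separation there is $\alpha\in\R^n$ with
\[
\alpha\cdot r>2mK\qquad\text{and}\qquad|\alpha\cdot g_\tau|\le1\ \text{ whenever }|\tau|=m+1 .
\]
Let $S$ be the family that contains $\lceil r_i\rceil$ copies of $a_i$ for each $i$, every copy carrying the value $\alpha_i$. Since $r$ is reduced, $S$ is zero-sum free. We will find a $K$-robust subfamily.

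For $U\subset S$, let $\lin(U)$ and $\Gamma(U)$ be the subspace and the group generated by $U$, and put
\begin{gather*}
\iota(U)=[\Z^m\cap\lin(U):\Gamma(U)],\qquad
\psi(U)=K\Bigl(2\dim\lin(U)+\frac1{\iota(U)}\Bigr),\\
F(U)=\max\Bigl\{\sum_{i\in U}\alpha_ix_i:\ x\in[0,1]^U,\ \sum_{i\in U}x_ia_i=0\Bigr\}.
\end{gather*}
We have $F(S)\ge\alpha\cdot r$, and therefore $F(S)-\psi(S)>-K=F(\emptyset)-\psi(\emptyset)$. Fix an inclusion-minimal maximiser $U$ of $F-\psi$. Then $U\ne\emptyset$, so $k=\dim\lin(U)\ge1$. Moreover,
\begin{equation}\label{eq:max}
\psi(U)-\psi(J)\le F(U)-F(J)\qquad(J\subset U).
\end{equation}
Let $x$ be an optimal vertex of the linear program defining $F(U)$.

We need two estimates. A \emph{basis} of $U$ is a linearly independent subfamily of size $k$. First, if $B$ is a basis of $U$ and $y\in\R^U_{\ge0}$ satisfies $\sum y_ia_i=0$, then
\begin{equation}\label{eq:basis}
\sum_{i\in U}\alpha_iy_i\le\frac1{\iota(B)}\sum_{i\in U\setminus B}y_i .
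\end{equation}
To prove this, extend $B$ to a nonsingular $m\times m$ submatrix $A_\gamma$. The group $(\Z^m\cap\lin(B))/\Gamma(B)$ embeds into $\Z^m/A_\gamma\Z^m$, so $|\det A_\gamma|\ge\iota(B)$. Choose $w\in\R^m$ with $w\cdot a_j=\alpha_j$ for $j\in\gamma$. For every other column $a_i$ of $A$,
\[
|\alpha_i-w\cdot a_i|\,|\det A_\gamma|=|\alpha\cdot g_{\gamma\cup\{i\}}|\le1 .
\]
Since $\sum\alpha_iy_i=\sum(\alpha_i-w\cdot a_i)y_i$, the estimate \eqref{eq:basis} follows.

Second, let $J\subset U$ and $t>0$, and suppose that every linearly independent subfamily of $J$ extends to a basis $B$ of $U$ with $\iota(B)\ge t$. Then
\begin{equation}\label{eq:delete}
|U\setminus J|\ge t\,(\psi(U)-\psi(J)).
\end{equation}
Indeed, write $x$ as a sum of vectors on extreme rays of the cone $\{y\in\R^U_{\ge0}:\sum y_ia_i=0\}$. The support of each summand is a minimal linearly dependent family. The summands supported in $J$ contribute at most $F(J)$ in total to the objective. For any other summand $y$, the family $\supp(y)\cap J$ is linearly independent, so \eqref{eq:basis} bounds its contribution by $t^{-1}\sum_{i\in U\setminus J}y_i$. Hence $F(U)\le F(J)+|U\setminus J|/t$, and \eqref{eq:max} gives \eqref{eq:delete}.

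Now identify $\Gamma(U)$ with $\Z^k$. Note that $\iota(J)=\iota(U)[\Z^k:\Gamma(J)]$ for every $J\subset U$ of rank $k$. We verify that $U$ is $K$-robust in $\Z^k$.

(R1). The function $\psi$ is monotone under inclusion, and $F(\supp(x))=F(U)$. By the minimality of $U$, the vertex $x$ has full support. So all but at most $k$ of its entries equal $1$, and $\sigma(U)=\sum(1-x_i)a_i\in kQ(U)$.

(R2). Let $w\in\Z^k$ be a facet normal of the zonotope $\sum_{i\in U}[-a_i,a_i]$. Then $J=\{i\in U:w\cdot a_i=0\}$ has rank $k-1$, so $\psi(U)-\psi(J)\ge K$. Let $l\in U$ maximise $|w\cdot a_l|$. Any linearly independent subfamily of $J$ extends to a basis $B\subset J\cup\{l\}$ of $U$. Taking $w$ primitive, we have $\iota(B)\ge[\Z^k:\Gamma(B)]\ge|w\cdot a_l|$. By \eqref{eq:delete},
\[
\sum_{i\in U}|w\cdot a_i|\ge|U\setminus J|\ge K\max_{i\in U}|w\cdot a_i| .
\]
Thus $KQ(U)$ satisfies all facet inequalities of the zonotope.

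(R3). By \eqref{eq:max} with $J=\emptyset$, we have $F(U)\ge K$. Applying \eqref{eq:basis} to $x$ and a basis whose absolute determinant $\delta$ in $\Z^k$ is largest, we get $F(U)\le|U|/\delta$.

(R4). Let $H\subset\Z^k$ have index $q\ge2$, and suppose that $J=\{i\in U:a_i\in H\}$ has rank $k$. Then $\iota(J)\ge q\,\iota(U)$, so $\psi(U)-\psi(J)\ge K/(2\iota(U))$. Any linearly independent subfamily of $J$ extends to a basis $B\subset J$, and $\iota(B)\ge q\,\iota(U)$. By \eqref{eq:delete}, $|U\setminus J|\ge Kq/2$.

So $U$ is $K$-robust and zero-sum free. Since $k\le m$, this contradicts Proposition \ref{prop:zero}.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}

Take $z^*$ from Lemma \ref{lem:reduced}, let $r=x^*-z^*$, and assume \eqref{eq:normal}. Put
\[
\epsilon=\frac1{18m},\qquad N_0=\Bigl\lceil\frac{4m(m+1)\kappa(m)^2}{\epsilon^2}\Bigr\rceil,\qquad N(m)=N_0+2m+1 .
\]
We have to find $\tau$ with $|\tau|\le N(m)$ and $\|r\|_2+1\le\Delta(A_\tau)$. Choose $\gamma$ with $|\det A_\gamma|=\Delta_m$ and let $\bar a_i=A_\gamma^{-1}a_i$. Call an index $i\notin\gamma$ \emph{large} if $\|\bar a_i\|_1>\epsilon$.

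Suppose first that there are at least $N_0$ large indices. Let $\tau$ consist of $\gamma$ and $N_0$ of them. Then
\[
\frac{\Delta(A_\tau)^2}{\Delta_m^2}=\det\Bigl(I_m+\sum_{i\in\tau\setminus\gamma}\bar a_i\bar a_i^\top\Bigr)
\ge\sum_{i\in\tau\setminus\gamma}\|\bar a_i\|_2^2\ge\frac{N_0\epsilon^2}m\ge4(m+1)\kappa(m)^2 .
\]
By Proposition \ref{prop:reduced}, $\|r\|_2+1\le2\sqrt{m+1}\,\kappa(m)\Delta_m\le\Delta(A_\tau)$, as required.

Otherwise, let $\tau$ consist of $\gamma$, all large indices, all $i$ with $r_i\notin\Z$, and one index at which $r$ is largest. Then $|\tau|\le N(m)$. Put $\rho=[n]\setminus\tau$ and $s=\|r_\rho\|_1\in\Z$. The proofs in \cite{ACH,AAJO} move a cube along the segment $[0,r]$. We do this only in the coordinates $\tau$, and follow a monotone lattice path in the coordinates $\rho$.

\emph{The path.}
Let $E=\ker(A_\tau)\subset\R^\tau$ and $d=\dim E$. Define $R:\R^\rho\to\R^\tau$ by $(Rp)_\gamma=A_\gamma^{-1}A_\rho p$ and $(Rp)_{\tau\setminus\gamma}=0$. A vector $x$ lies in $\ker(A)$ if and only if $x_\tau+Rx_\rho\in E$. In particular, $v=r_\tau+Rr_\rho\in E$. As $\rho$ contains no large index, $\|Rp\|_1\le\epsilon\|p\|_1$.

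If $s>0$, apply Lemma \ref{lem:steinitz} in $(\R^\gamma,\|\cdot\|_1)$ to the vectors $Re_i-Rr_\rho/s$, $i\in\rho$, taken with multiplicities $r_i$. Their norms are at most $2\epsilon$. We obtain distinct integer points $0=p_0\le p_1\le\dots\le p_s=r_\rho$ with $\|R(p_j-(j/s)r_\rho)\|_1\le2m\epsilon$. Let
\[
I_j=[0,1]\cap\Bigl[\frac{2j-1}{2s},\frac{2j+1}{2s}\Bigr]\qquad(0\le j\le s).
\]
If $s=0$, let $p_0=0$ and $I_0=[0,1]$. In both cases the vectors $y_j(t)=R(p_j-tr_\rho)$ satisfy
\begin{equation}\label{eq:shift}
\|y_j(t)\|_1\le3m\epsilon=1/6\quad(t\in I_j),\qquad y_0(0)=y_s(1)=0 .
\end{equation}
With $\square=(-1/2,1/2)^\tau$, define the convex sets
\begin{equation}\label{eq:W}
W_j=E\cap(Rp_j+I_jr_\tau+\square)=\bigcup_{t\in I_j}\bigl(tv+E\cap(y_j(t)+\square)\bigr).
\end{equation}

\emph{An upper bound for the total volume.}
The group $\mathcal H=\{x\in\ker(A):x_\rho\in\Z^\rho\}$ is a union of translates of $E\times\{0\}$, one for each point of $\Z^\rho$. Since $A\Z^n=\Z^m$, the map $p\mapsto A_\rho p$ sends $\Z^\rho$ onto $\Z^m/A_\tau\Z^\tau$, a group of order $\gcd(A_\tau)$. The kernel of this map is the projection of $\Lambda(A)$ to $\Z^\rho$. Hence $\mathcal H/\Lambda(A)$ consists of $\gcd(A_\tau)$ copies of the torus $E/\Lambda(A_\tau)$. Each copy has volume $\det\Lambda(A_\tau)=\Delta(A_\tau)/\gcd(A_\tau)$, so the total volume is $\Delta(A_\tau)$.

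To each pair $(j,w)$ with $w\in W_j$ assign the point $(w-Rp_j,\,p_j)\in\mathcal H$. Distinct pairs give distinct points, and we claim that these are distinct modulo $\Lambda(A)$ as well. Suppose that two of them differ by $h\in\Lambda(A)$. Their $\tau$-parts lie in $tr_\tau+\square$ and $t'r_\tau+\square$ for some $t\in I_j$ and $t'\in I_{j'}$, and we may order them so that $j\le j'$ and $t\le t'$. Then
\[
0\le h_\rho=p_{j'}-p_j\le r_\rho,\qquad-1<h_i<r_i+1\quad(i\in\tau).
\]
As $h$ is integral, $0\le h_i\le\lceil r_i\rceil$ for all $i$. Since $r$ is reduced, $h=0$. This proves the claim, and consequently
\begin{equation}\label{eq:pack}
\sum_{j=0}^s\vol_d(W_j)\le\Delta(A_\tau).
\end{equation}

\emph{A lower bound for the total volume.}
We show that
\begin{equation}\label{eq:tube}
\sum_{j=0}^s\vol_d(W_j)\ge\|v\|_2+\frac{2s}3+1 .
\end{equation}
If $v=0$, each term is at least $1$ by Lemma \ref{lem:cube}(i). Let $v\ne0$ and $I_j=[t_-,t_+]$. Apply Lemma \ref{lem:cube}(i) to the subspace $E\cap v^\perp$. By \eqref{eq:shift} and \eqref{eq:W}, the slice $W_j\cap(tv+v^\perp)$ has $(d-1)$-dimensional volume at least $1$ for each $t\in I_j$. So the part of $W_j$ between the hyperplanes $t_\pm v+v^\perp$ has volume at least $(t_+-t_-)\|v\|_2$. By Lemma \ref{lem:cube}(ii), the two parts beyond these hyperplanes have volumes at least $1/2-\|y_j(t_\pm)\|_1$. There are $2s+2$ such end parts in all. By \eqref{eq:shift}, two of them have volume at least $1/2$, and the others have volume at least $1/3$. Summing gives \eqref{eq:tube}.

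Finally, $\|v\|_2\ge\|r_\tau\|_2-s/18$. Since $\tau$ contains an index at which $r$ is largest,
\[
\|r\|_2^2\le\|r_\tau\|_2^2+s\|r\|_\infty\le(\|r_\tau\|_2+s/2)^2 .
\]
Thus $\|r\|_2\le\|v\|_2+2s/3$. Together with \eqref{eq:pack} and \eqref{eq:tube}, this gives $\|r\|_2+1\le\Delta(A_\tau)$. \qed

\section{Proof of Corollary \ref{cor:graver}}

Let $h$ belong to the Graver basis. We may assume that $\gcd(A)=1$, $h\ge0$ and $h_1\ge1$. Every extreme ray of the cone $\ker(A)\cap\R^n_{\ge0}$ is generated by one of the vectors $\pm g_\tau$. Hence $h=\sum_j\lambda_jg^j$, where $\lambda_j\ge0$ and each $g^j$ is a nonnegative vector of the form $\pm g_\tau$. Put
\[
y=\frac1{h_1}\sum_{j:\,g^j_1>0}\lambda_jg^j .
\]
Then $0\le y\le h$ and $y_1=1$. Each $g^j_1$ occurring in this sum is at least $1$, so the coefficients $\lambda_j/h_1$ add up to at most $1$. Thus $y\in\CC(A)$.

The vector $r=h-y\in\ker(A)$ satisfies $0\le r\le h-e_1$. A nonzero $h'\in\Lambda(A)$ with $0\le h'\le h-e_1$ would give the forbidden decomposition $h=h'+(h-h')$, so $r$ is reduced. By Proposition \ref{prop:reduced}, $h=r+y\in(\kappa(m)+1)\,\CC(A)$. The norm bound follows from $\|g_\tau\|_1\le(m+1)\Delta_m$. \qed

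\end{document}
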